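\documentclass[11pt]{amsart}
\usepackage[top=1.25in,bottom=1.25in,left=1in,right=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathcal{C}}
\newcommand{\Creg}{\mathcal{C}_{\rm reg}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\grp}[1]{\langle{#1}\rangle}
\newcommand{\from}{\colon\thinspace}
\newcommand{\ip}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Stab}{Stab}

\title[The Monod--Shalom classes and quasi-isometry]{The Monod--Shalom classes are not closed under quasi-isometry}
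\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Monod asked whether the non-vanishing of $H^2_b(G,\ell^2(G))$ is a quasi-isometry invariant of finitely generated groups. We show that it is not. We construct two bi-Lipschitz equivalent finitely generated groups such that the first is acylindrically hyperbolic, while the second has trivial second bounded cohomology with coefficients in every mixing unitary representation. The first group is a quotient by a spinning family on a projection complex. The vanishing for the second comes from bending paths at vertices with infinite stabilizer.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Bounded cohomology with Hilbert space coefficients was proposed by Monod--Shalom as a test for negative curvature, and it underlies their rigidity theorems for orbit equivalence~\cite{MS}. They considered two classes of countable groups. A group $G$ belongs to $\Creg$ if $H^2_b(G,\ell^2(G)) \neq 0$. It belongs to $\C$ if $H^2_b(G,\pi) \neq 0$ for some unitary representation $\pi$ that is \emph{mixing}, meaning that its matrix coefficients vanish at infinity. Thus $\Creg \subseteq \C$. The class $\Creg$ contains the non-elementary hyperbolic groups~\cite{MMS} and, more generally, all acylindrically hyperbolic groups~\cite{Ham,HO}; see also~\cite[Section~2.4]{Osin}.

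Monod--Shalom proved that both classes are closed under measure equivalence~\cite[Section~7]{MS}. In his 2006 ICM address, Monod asked whether membership in $\Creg$ is also a quasi-isometry invariant~\cite[Problem~J]{Monod}.

There is some evidence in favor of this. The vanishing of the first $\ell^2$--Betti number is a quasi-isometry invariant~\cite{BV}. So is relative hyperbolicity~\cite{Drutu}, and there are partial results of the same kind for acylindrical hyperbolicity~\cite{GHPS,HMP}. On the other side, Burger--Monod showed that certain cocompact lattices in products of trees have no unbounded quasi-morphisms, although they are quasi-isometric to a product of free groups~\cite{BM}. Examples of that type cannot settle Monod's problem, since lattices in the same locally compact group are measure equivalent.

Our main theorem gives a negative answer for both classes at once.

\begin{theorem}\label{thm:main}
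There are finitely generated groups $G$ and $G'$ with the following properties.
\begin{enumerate}
\item There is a bijection $G \to G'$ that is bi-Lipschitz for the word metrics.
\item The group $G$ is acylindrically hyperbolic. In particular, $H^2_b(G,\ell^2(G))$ is infinite dimensional.
\item We have $H^2_b(G',\pi) = 0$ for every mixing unitary representation $\pi$ of $G'$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{co:classes}
Among finitely generated groups, neither $\Creg$ nor $\C$ is closed under quasi-isometry.
\end{corollary}

By the theorem of Monod--Shalom, $G'$ is not measure equivalent to any group in $\C$. In particular, no group measure equivalent to $G'$ is acylindrically hyperbolic; compare~\cite[Question~2.20]{Osin}. We emphasize that item (3) concerns all bounded classes. Ruling out actions on hyperbolic spaces, or even all quasi-cocycles, would not address the classes that survive in ordinary cohomology. We make no claim about finitely presented groups.

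Thom studied a variant of $\Creg$ defined through quasi-cocycles~\cite{Thom}. A map $b \from G \to \ell^2(G)$ is a \emph{quasi-cocycle} if $\|b(gh) - b(g) - g\,b(h)\|$ is bounded independently of $g$ and $h$. The same two groups handle this variant.

\begin{theorem}\label{thm:quasicocycles}
The groups in Theorem~\ref{thm:main} can be chosen so that there is an unbounded quasi-cocycle $G \to \ell^2(G)$, whereas every quasi-cocycle $G' \to \ell^2(G')$ is bounded.
\end{theorem}

Our groups have the form $G = N \rtimes Q$ and $G' = N \rtimes Q'$, where $Q$ and $Q'$ are free groups acting on a $9$--regular tree $T$. The group $Q$ fixes an end of $T$, whereas $Q'$ inverts edges. Nevertheless, there is a bi-Lipschitz bijection $Q \to Q'$ that commutes with the orbit maps to $T$. We build it in the manner of Papasoglu--Whyte~\cite{PW} and Behrstock--Neumann~\cite{BN}, and we extend it to the semidirect products as Dyubina did for wreath products~\cite{Dyubina}.

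The construction of $N$ draws on the work of Clay--Mangahas~\cite{CM}. Following a strategy of Dahmani--Hagen--Sisto~\cite{DHS}, they study quotients of projection complexes by \emph{bending} paths: the part of a path beyond a vertex is moved by an element fixing that vertex, and a suitable bend is shown to improve any path that fails to close up. They conclude that quotients by spinning families remain acylindrically hyperbolic. We apply this conclusion to eliminate the infinitely many auxiliary generators that go into $N$.

We then use an operation that resembles their bending to prove the vanishing. A bounded $2$--cocycle on $G'$ assigns to a path a vector, its area. The group $N$ is designed so that any path can be replaced by two others, whose areas add up to nearly the original area, placed at the two ends of an edge of $T$. Since $Q'$ inverts the edge, we may assume that the larger area sits at whichever end we like. We collect one such path from each of the nine edges at a vertex and bend their concatenation until the nine areas are almost orthogonal. This multiplies the norm of the area by at least about $\sqrt{9}/2 > 1$. On the other hand, only one of the nine edges points toward the end fixed by $Q$, and for this reason a certain complexity, the weight, does not increase. This imbalance is a Ponzi scheme of the kind studied by Block--Weinberger~\cite{BW}. It forces all areas to be uniformly bounded, and so the cocycle is a coboundary.

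\subsection{Outline of Paper}
In Section~\ref{sec:prelims} we state the results on projection complexes that we quote and prove a lemma on bounded cocycles. The groups $Q$ and $Q'$ are defined in Section~\ref{sec:tree}. Section~\ref{sec:grids} introduces weight and the grids used to replace one path by two. In Section~\ref{sec:spinning} we construct $N$ and prove that $N \rtimes Q$ is acylindrically hyperbolic. Section~\ref{sec:bending} contains the central estimate, Proposition~\ref{prop:area}. Theorems~\ref{thm:main} and~\ref{thm:quasicocycles} are proved in Sections~\ref{sec:proof main} and~\ref{sec:proof quasicocycles}.

\section{Projection complexes, spinning families and bounded cocycles}\label{sec:prelims}

This section contains the background for the two halves of the proof. Theorem~\ref{thm:CM} will be applied to obtain $G$, and Lemma~\ref{lem:descend} will be applied to $G'$.

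\subsection{Projection complexes and spinning families}\label{sec:projection}

Let $\Y$ be a set. Suppose that each $y \in \Y$ comes with a non-negative function $d_y$ on pairs of elements of $\Y \setminus \{y\}$ that is symmetric and satisfies the triangle inequality. Suppose also that for some $\theta \geq 0$:
\begin{itemize}
\item[(P1)] $\min\{d_y(x,z),d_z(x,y)\} \leq \theta$ for all distinct $x,y,z \in \Y$; and
\item[(P2)] for all $x,z \in \Y$, only finitely many $y$ satisfy $d_y(x,z) > \theta$.
\end{itemize}
From these data and a sufficiently large parameter, which we fix, Bestvina--Bromberg--Fujiwara construct a quasi-tree $\calP$ with vertex set $\Y$, the \emph{projection complex}~\cite{BBF}. A group $H$ that acts on $\Y$ preserving the functions $d_y$ also acts on $\calP$.

An \emph{equivariant $L$--spinning family}~\cite{CMM} consists of subgroups $R_y \leq \Stab_H(y)$, for $y \in \Y$, such that $hR_yh^{-1} = R_{hy}$ for all $h \in H$ and $d_y(x,rx) \geq L$ for all $x \neq y$ and all nontrivial $r \in R_y$. An action is a \emph{non-elementary WPD action} if there are two independent loxodromic elements satisfying the WPD condition of Bestvina--Fujiwara~\cite{BF}.

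\begin{theorem}[{Clay--Mangahas~\cite[Corollary~1.3]{CM}}]\label{thm:CM}
Suppose that the action of $H$ on $\calP$ is a non-elementary WPD action. Then for all sufficiently large $L$ and every equivariant $L$--spinning family $\{R_y\}$, the quotient $H/\grp{R_y \mid y \in \Y}$ is acylindrically hyperbolic.
\end{theorem}

\ip{Verifying the hypothesis.} We will only meet the WPD condition through the following criterion~\cite[Proposition~3.27]{BBF}; see also~\cite[Section~8]{CM}. There is a constant $C(\calP)$ such that $g \in H$ is a loxodromic WPD element as soon as some $y \in \Y$ satisfies
\begin{equation}\label{eq:wpd}
d_y(g^{-1}y,gy) > C(\calP) \quad \text{and} \quad |\Stab_H(y) \cap \Stab_H(gy)| < \infty.
\end{equation}
If $H$ is not virtually cyclic, then some conjugate of such a $g$ is independent of $g$, so the action is a non-elementary WPD action.

\subsection{Bounded cocycles}

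Let $\pi$ be a unitary representation of a group $H$ on a Hilbert space $\calH$, and let $X$ be an $H$--set. A \emph{bounded cocycle on $X$} is a bounded $H$--equivariant map $\omega \from X^3 \to \calH$ such that
\[ \omega(x,y,z) - \omega(w,y,z) + \omega(w,x,z) - \omega(w,x,y) = 0. \]
For $\beta \from X^2 \to \calH$ we write $\delta\beta(x,y,z) = \beta(x,y) + \beta(y,z) - \beta(x,z)$. The space $H^2_b(H,\pi)$ is the space of bounded cocycles on $X = H$ modulo those of the form $\delta\beta$ with $\beta$ bounded and equivariant. A bounded cocycle on a coset space $H/K$ represents a class by pull-back. If $K$ is amenable, then every class is represented in this way~\cite[Theorem~4.23]{Frigerio}.

We will use two observations repeatedly. First, every bounded cocycle can be written as $\omega = \delta\alpha$, where $\alpha(x,y) = \omega(o,x,y)$ for a base point $o$; here $\alpha$ need not be equivariant. Second, if $\pi$ is mixing, then no infinite subgroup fixes a nonzero vector, so $\omega$ vanishes on every triple with infinite stabilizer.

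\begin{lemma}\label{lem:descend}
Let $\pi$ be a mixing unitary representation of $H$, and let $K \leq H$ be a subgroup with a central element $\kappa$ of infinite order. Then every class in $H^2_b(H,\pi)$ is represented by a bounded cocycle on $H/K$.
\end{lemma}

\begin{proof}
Represent the class by a bounded cocycle $\omega = \delta\alpha$ on $H/\grp{\kappa}$. The fiber of $H/\grp{\kappa} \to H/K$ over $hK$ is fixed pointwise by $h\kappa h^{-1}$. Hence $\omega$ vanishes on triples contained in one fiber.

Let $U$ and $U'$ be fibers. For $e = (u,u')$ and $f = (v,v')$ in $U \times U'$, set
\[ D(e,f) = \omega(u,u',v') - \omega(u,v,v') = \alpha(u,u') - \alpha(v,v') + \alpha(u',v') - \alpha(u,v). \]
If $g = (w,w')$ is a third point of $U \times U'$, then
\[ D(e,f) + D(f,g) - D(e,g) = \omega(u',v',w') - \omega(u,v,w) = 0. \]
Thus there is a map $\beta \from U \times U' \to \calH$, unique up to an additive constant, with $D(e,f) = \beta(e) - \beta(f)$. Its image has diameter at most $2\|\omega\|_\infty$. Choose the constant so that the circumcenter of the image is $0$. Doing this for all pairs of fibers defines a bounded map $\beta$ on $(H/\grp{\kappa})^2$, which is equivariant because the choice is canonical.

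Suppose that $u_i$ and $v_i$ lie in the same fiber for $i = 0,1,2$, and write $D_{ij} = D((u_i,u_j),(v_i,v_j))$. The formula for $D$ in terms of $\alpha$ gives
\[ \omega(u_0,u_1,u_2) - \omega(v_0,v_1,v_2) = D_{01} + D_{12} - D_{02} = \delta\beta(u_0,u_1,u_2) - \delta\beta(v_0,v_1,v_2). \]
Therefore $\omega - \delta\beta$ descends to $H/K$.
\end{proof}

\section{Two free groups acting on a tree}\label{sec:tree}

Here we define $Q$ and $Q'$ and produce the bi-Lipschitz map of Theorem~\ref{thm:main}. Let $T$ be the $9$--regular tree. Fix a vertex $v_0$ and an end of $T$. The \emph{parent} of a vertex is its neighbor in the direction of that end.

\begin{proposition}\label{prop:two groups}
There are finitely generated non-abelian free groups $Q$ and $Q'$ acting on $T$ with the following properties.
\begin{enumerate}
\item The group $Q$ is transitive on vertices and preserves the parent relation.
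\item For each neighbor $u$ of $v_0$, some element of $Q'$ exchanges $u$ and $v_0$.
\item There is a bi-Lipschitz bijection $\psi \from Q \to Q'$ with $\psi(1) = 1$ and $\psi(q)v_0 = qv_0$ for all $q \in Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each neighbor $u$ of $v_0$, choose an automorphism of $T$ that fixes the end and takes $v_0$ to $u$, and another automorphism that exchanges $u$ and $v_0$. Let $S$ and $S'$ be the two resulting sets of nine automorphisms. Let $F$ be a free group of rank two acting trivially on $T$. Set $Q = F * F(S)$ and $Q' = F * F(S')$, where $F(S)$ denotes the free group on $S$. Items (1) and (2) are clear.

For each $k \geq 1$ there is an injection $F \times \{1,\dots,k\} \to F$ that moves the $F$--coordinate a bounded distance: extend a reduced word by $k$ more letters in $k$ different ways. By the Schr\"oder--Bernstein argument there is a bijection with the same property. Composing such bijections, their inverses and a transposition, we find a constant $C$ for which the following holds. Whenever $A$ and $A'$ are sets with at most $18$ elements, $s \in A$ and $s' \in A'$, there is a bijection $F \times A \to F \times A'$ that takes $(1,s)$ to $(1,s')$ and moves the $F$--coordinate by at most $C$.

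Call a coset $gF \subset Q$ a \emph{block}, and call $gv_0$ its \emph{color}. A \emph{port} of this block is a pair $(x,s)$ with $x \in gF$ and $s \in S^{\pm 1}$; it leads to the block $xsF$. The blocks form a tree in which the edges at a block correspond to its ports. As $F$ acts trivially on $T$, the block $xsF$ has color $gsv_0$, which is a neighbor of $gv_0$. So for each neighbor $u$ of $gv_0$, the ports leading to the color $u$ form a set $gF \times A_u$ with $\emptyset \neq A_u \subseteq S^{\pm 1}$. The same description applies to $Q'$.

We define $\psi$ one block at a time, moving outward from the identity map $F \to F$. Suppose that blocks $gF$ and $g'F$ of the same color have been matched by $\psi(gf) = g'f$. Unless these are the initial blocks, suppose also that we entered them from a matched pair of blocks through ports based at $g$ and $g'$. For each neighboring color $u$, use the bijections above to match the ports of $gF$ leading to $u$ with those of $g'F$ leading to $u$, so that the entry ports correspond. For every other matched pair of ports $(x,s)$ and $(x',s')$, set $\psi(xsf) = x's'f$ for $f \in F$.

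This produces a bijection that preserves colors and is isometric on blocks. For matched ports as above, $\psi(x)$ is within $C$ of $x'$, so $\psi(x)$ and $\psi(xs)$ are within $C+1$ of each other. The same holds for $\psi^{-1}$, which proves (3).
\end{proof}

\ip{The group $\Gamma$.} Let $I$ be the underlying set of $Q$. The group $Q$ acts on $I$ by left multiplication, and $Q'$ acts by $q' \cdot x = \psi^{-1}(q'\psi(x))$. Both actions are free and transitive. Thus
\[ \Gamma = Q * Q' \]
acts on $I$ and on $T$. By Proposition~\ref{prop:two groups}(3), the surjection $x \mapsto xv_0$ from $I$ to the vertices of $T$ is $\Gamma$--equivariant.

A \emph{$\Gamma$--group} is a group with an action of $\Gamma$ by automorphisms, written $g \mapsto \gamma(g)$. An element of a $\Gamma$--set is \emph{supported} on $I_0 \subset I$ if it is fixed by every $\gamma$ that fixes $I_0$ pointwise. For instance, each vertex of $T$ is supported on a single point.

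\begin{lemma}\label{lem:bilipschitz}
Let $N$ be a $\Gamma$--group generated by elements $a_x$ and $c_x$, for $x \in I$, such that $\gamma(a_x) = a_{\gamma x}$ and $\gamma(c_x) = c_{\gamma x}$. Then $N \rtimes Q$ and $N \rtimes Q'$ are finitely generated and bi-Lipschitz equivalent.
\end{lemma}

\begin{proof}
The groups are generated by $a_1$, $c_1$ and a basis of $Q$ or $Q'$, respectively. Consider the bijection $nq \mapsto n\psi(q)$. We have $(nq)a_1 = (na_q)q$ and $(n\psi(q))a_1 = (na_q)\psi(q)$, and likewise for $c_1$. So the bijection and its inverse preserve the edges of the Cayley graphs labeled $a_1$ or $c_1$. The remaining edges are stretched by a bounded amount because $\psi$ is bi-Lipschitz.
\end{proof}

\section{Chains and grids}\label{sec:grids}

The goal of this section is to construct a countable free $\Gamma$--group $\Phi$ in which every path of a certain kind can be replaced by two others. The properties needed later are Lemmas~\ref{lem:grid} and~\ref{lem:merge}.

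The group $\Phi$ will be an increasing union of countable free $\Gamma$--groups $\Phi_k$. Each of them has two bases. The \emph{standard basis} is permuted by $\Gamma$, and the \emph{adapted basis} is permuted by $Q$. For $\Phi_0$ both bases are $\{a_x,c_x \mid x \in I\}$, with $\Gamma$ acting on the indices. Each basis of $\Phi_{k+1}$ will contain the corresponding basis of $\Phi_k$, so the following definitions do not depend on $k$.

\ip{Length and weight.} For $g \in \Phi_k$, let $|g|$ be the number of letters $c_x^{\pm 1}$ in the reduced word for $g$ in the adapted basis. This function is symmetric, subadditive and $Q$--invariant. We say that $g$ is \emph{short} if $|\gamma(g)| \leq 1$ for all $\gamma \in \Gamma$. Each $c_x$ is short, and so is each element of $\grp{a_x \mid x \in I}$.

A \emph{chain} is a sequence $\xi = (g_0,\dots,g_n)$, with $n \geq 1$, such that each $g_{i-1}^{-1}g_i$ is short. Its \emph{length} and \emph{weight} are
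\[ \len(\xi) = \sum_{i=1}^n |g_{i-1}^{-1}g_i| \qquad \text{and} \qquad \wt(\xi) = \max_{\gamma \in \Gamma}\, \len(\gamma(\xi)) \leq n. \]
Weight is invariant under left translation and under $\Gamma$.

\ip{Grids.} A \emph{tag} is either an ordered pair of adjacent vertices of $T$ or an additional symbol $\circ$ fixed by $\Gamma$. For each chain $\xi = (g_0,\dots,g_n)$ in $\Phi_k$ with $g_0 = 1$, and each tag $\tau$, take new letters $p_{ij} = p_{ij}(\xi,\tau)$ for $0 \leq i < j \leq n$. The standard basis of $\Phi_{k+1}$ is obtained from that of $\Phi_k$ by adding all of these letters, and we set
\[ \gamma(p_{ij}(\xi,\tau)) = p_{ij}(\gamma(\xi),\gamma\tau). \]
Put $p_{ii} = g_i$. The array $(p_{ij})_{0 \leq i \leq j \leq n}$ is a \emph{grid over $\xi$ with tag $\tau$}. Its two \emph{sides} are
\[ \xi^- = (p_{00},p_{01},\dots,p_{0n}) \qquad \text{and} \qquad \xi^+ = (p_{0n},p_{1n},\dots,p_{nn}). \]
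When $\tau = (u,v)$, we call $\xi^-$ the \emph{side at $u$} and $\xi^+$ the \emph{side at $v$}.

To define the adapted basis, we assign to the grid an integer $m = m(\xi,\tau)$ between $0$ and $n$:
\begin{itemize}
\item if $\tau = \circ$, then $m$ is the least index with $\sum_{i=1}^m |g_{i-1}^{-1}g_i| = \lfloor \len(\xi)/2 \rfloor$;
\item if $\tau = (u,v)$ and $v$ is the parent of $u$, then $m = n$; and
\item if $\tau = (u,v)$ and $u$ is the parent of $v$, then $m = 0$.
\end{itemize}
The index in the first case exists because each summand is $0$ or $1$. Writing $\med$ for the median of three integers, we add to the adapted basis the elements
\[ z_{ij} = g_{\med(i,j,m)}^{-1}\,p_{ij}, \qquad 0 \leq i < j \leq n. \]
The result is a basis of $\Phi_{k+1}$, since we have only multiplied each new letter by an element of $\Phi_k$. As $Q$ preserves both $|\cdot|$ and the parent relation, we have $m(q(\xi),q\tau) = m(\xi,\tau)$ for $q \in Q$. Hence $Q$ permutes the adapted basis. This completes the construction of $\Phi = \bigcup_k \Phi_k$. By induction on $k$, every element of $\Phi$ is supported on a finite set.

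\begin{lemma}\label{lem:grid}
Let $(p_{ij})$ be a grid over $\xi$ with tag $\tau$. The following statements hold.
\begin{enumerate}
\item If $|i - i'| \leq 1$ and $|j - j'| \leq 1$, then $p_{ij}^{-1}p_{i'j'}$ is short. In particular, both sides are chains.
\item If $\tau = \circ$, then both sides have weight at most $\lceil \wt(\xi)/2 \rceil$.
\item Suppose that $\tau$ is $(u,v)$ or $(v,u)$, let $\eta$ be the side at $v$, and let $\gamma \in \Gamma$. Then $\len(\gamma(\eta))$ equals $\len(\gamma(\xi))$ if $\gamma u$ is the parent of $\gamma v$, and equals $0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying an element on either side by a letter $z_{ij}^{\pm 1}$ does not change $|\cdot|$. Hence
\[ |p_{ij}^{-1}p_{i'j'}| = |g_{\med(i,j,m)}^{-1}\,g_{\med(i',j',m)}|. \]
In the situation of (1) the two medians differ by at most $1$, so this number is at most $1$. Further, $\med(0,j,m) = \min\{j,m\}$ and $\med(i,n,m) = \max\{i,m\}$, so
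\[ \len(\xi^-) = \sum_{i=1}^m |g_{i-1}^{-1}g_i| \qquad \text{and} \qquad \len(\xi^+) = \sum_{i=m+1}^n |g_{i-1}^{-1}g_i|. \]
Any $\gamma \in \Gamma$ takes our grid to a grid over $\gamma(\xi)$ with tag $\gamma\tau$. Applying these formulas to that grid, with its own value of $m$, gives all three items.
\end{proof}

It follows from item (1) that $\Phi$ is generated by short elements. Item (3) lets us join nine sides with no gain in weight.

\begin{lemma}\label{lem:merge}
Let $u_1,\dots,u_9$ be the neighbors of $v_0$. For each $i$, take a grid with tag $(v_0,u_i)$ or $(u_i,v_0)$ over a chain of weight at most $w$, and let $\eta_i$ be a left translate of its side at $v_0$. Suppose that the first entry of $\eta_{i+1}$ is the last entry of $\eta_i$ multiplied on the right by a power of $a_1$. Then listing $\eta_1,\dots,\eta_9$ in order gives a chain of weight at most $w$.
\end{lemma}

\begin{proof}
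Fix $\gamma \in \Gamma$. The connecting steps are sent by $\gamma$ to powers of a letter $a_x$, so they contribute nothing to the length. Exactly one of the vertices $\gamma u_i$ is the parent of $\gamma v_0$. By Lemma~\ref{lem:grid}(3), the corresponding $\gamma(\eta_i)$ has length at most $w$ and the other eight have length $0$.
\end{proof}

\section{Finite generation via spinning}\label{sec:spinning}

We now pass from $\Phi$ to $N$ in two steps. We first enlarge $\Phi$ to a group $E$, in order to give infinite stabilizers to triangles with short sides. We then take a quotient by a spinning family, in order to express every element in terms of the $a_x$ and $c_x$. The outcome is Proposition~\ref{prop:N}.

\ip{The group $E$.} Let $\Sigma$ be the set of pairs $\sigma = (g,h)$ of elements of $\Phi$ such that $g$, $h$ and $g^{-1}h$ are short. Take a new letter $t_\sigma$ for each $\sigma \in \Sigma$, and let $E_0 = \Phi * F(t_\sigma \mid \sigma \in \Sigma)$. Let $J \leq E_0$ be generated by all of the $a_x$ together with the elements
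\[ t_\sigma, \quad g^{-1}t_\sigma g, \quad h^{-1}t_\sigma h \qquad \text{for } \sigma = (g,h) \in \Sigma. \]
Define
\[ E = \grp{E_0,\kappa \mid \kappa j = j\kappa \text{ for all } j \in J}. \]
This is a countable $\Gamma$--group, with $\gamma(t_\sigma) = t_{\gamma(\sigma)}$ and $\gamma(\kappa) = \kappa$, and each of its elements is supported on a finite set. It is generated by the $\Gamma$--invariant set $\calS$ consisting of the short elements of $\Phi$, the $t_\sigma$ and $\kappa$.

Let $\chi \from E \to \Z$ be the homomorphism that sends each $a_x$, each $t_\sigma$ and $\kappa$ to $1$, and sends the other standard basis elements of $\Phi$ to $0$. It is $\Gamma$--invariant.

In a tree with oriented edges, a path is \emph{directed} if it follows the orientation of each of its edges. A directed path never backtracks. A \emph{turn} is a directed path with two edges.

\begin{lemma}\label{lem:tree}
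The group $E \rtimes Q$ acts, preserving orientations, on an oriented tree $Y$ with a base vertex $y_0$ so that the following statements hold.
\begin{enumerate}
\item Each $a_x$ fixes $y_0$, and each element of $\calS$ moves $y_0$ a distance at most $1$.
\item Each turn has trivial stabilizer in $E \rtimes Q$.
\item There is an $E$--invariant labeling of the turns by elements of $\grp{a_x \mid x \in I}$ such that, for every $W$ in this group and every $x \in I$, the path $(c_x^{-1}y_0,\,y_0,\,Wc_xy_0)$ is a turn with label $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We will write $E$ as a multiple HNN extension with stable letters $c_x$.

Let $B \leq \Phi$ be generated by the adapted basis elements other than the $c_x$. Then $\Phi$ acts on a Bass--Serre tree with vertex set $\Phi/B$ and with one edge from $fB$ to $fc_xB$ for each pair $(f,x) \in \Phi \times I$. The distance from $B$ to $gB$ is $|g|$.

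Let $\sigma = (g,h) \in \Sigma$. The vertices $B$, $gB$ and $hB$ are pairwise at distance at most $1$. If they coincide, we set $s_\sigma = t_\sigma$. Otherwise they form the set of endpoints of a unique edge $(f,x)$, and we set
\[ x_\sigma = x, \qquad s_\sigma = f^{-1}t_\sigma f, \qquad s'_\sigma = c_x^{-1}s_\sigma c_x. \]
These definitions are $Q$--equivariant, and $E_0 = \Phi * F(s_\sigma \mid \sigma \in \Sigma)$. Adding the generators $s'_\sigma$ by Tietze moves exhibits $E_0$ as a multiple HNN extension of
\[ Z_0 = B * F(s_\sigma) * F(s'_\sigma), \]
in which $c_x$ conjugates $C_x = \grp{s_\sigma \mid x_\sigma = x}$ to $C'_x = \grp{s'_\sigma \mid x_\sigma = x}$.

Each of $t_\sigma$, $g^{-1}t_\sigma g$ and $h^{-1}t_\sigma h$ is a $B$--conjugate of $s_\sigma$ or $s'_\sigma$. Hence $J \leq Z_0$. It follows that $E$ is the multiple HNN extension of
\[ Z = \grp{Z_0,\kappa \mid \kappa j = j\kappa \text{ for all } j \in J} \]
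with the same stable letters and associated subgroups. Let $Y$ be its Bass--Serre tree and let $y_0$ be the coset $Z$. For $e \in E$, orient the edge from $ey_0$ to $ec_xy_0$ in that direction and say that it has \emph{type} $x$. As $Q$ preserves $Z$ and permutes the $c_x$, the action extends to $E \rtimes Q$. A short element lies in $B$ or in some $Bc_x^{\pm 1}B$, and $t_\sigma,\kappa \in Z$. This proves (1).

The group $E$ preserves types, and $q \in Q$ sends type $x$ to type $qx$. Since $Q$ acts freely on $I$, edge stabilizers lie in $E$. The stabilizer of a turn centered at $y_0$ is therefore the intersection of a $Z$--conjugate of some $C'_x$ with a $Z$--conjugate of some $C_{x'}$. The retraction $Z \to F(s_\sigma)$ that kills $\kappa$, $B$ and the $s'_\sigma$ is trivial on the first of these groups and injective on the second. This proves (2).

Any turn can be written as $(ec_x^{-1}y_0,\,ey_0,\,ezc_{x'}y_0)$ with $e \in E$ and $z \in Z$, and the turn determines the double coset $C'_xzC_{x'}$. Label it by the image of $z$ under the retraction $Z \to \grp{a_x \mid x \in I}$ that kills $\kappa$ and all of the letters $z_{ij}$, $s_\sigma$ and $s'_\sigma$. This is well defined and satisfies (3).
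\end{proof}

\ip{The relators.} The words below are modeled on those used in the classical embedding theorems of small cancellation theory~\cite[Chapter~V]{LS}. Let $e_1,e_2,\dots$ be a sequence in $\calS$ in which each element of $\calS$ occurs infinitely often. For each $n$, choose a nonempty finite tuple $(x_1,\dots,x_k)$ in $I$ on which $e_n$ is supported. For $1 \leq i \leq n + 10$, let
\[ W_{n,i} = a_{x_1}^{\,l(n,i)}a_{x_2} \cdots a_{x_k}, \]
where the exponents $l(n,i) \geq 1$ are chosen so that distinct pairs $(n,i)$ give words of distinct lengths. Set
\[ r_n = e_n\,a_{x_1}^{m_n}\; c_{x_1}W_{n,1}\,c_{x_1}W_{n,2} \cdots c_{x_1}W_{n,n+10}\,c_{x_1}, \]
where $m_n \in \Z$ is chosen so that $\chi(r_n) = 0$.

A word $\gamma(W_{n,i})$ determines the pair $(n,i)$, then the tuple $(\gamma x_1,\dots,\gamma x_k)$, and hence the element $\gamma(r_n)$.

Let $\calR_L$ be the set of $E$--conjugates of the elements $\gamma(r_n)$ with $\gamma \in \Gamma$ and $n \geq L$. It is invariant under $\Gamma$ and under conjugation in $E \rtimes Q$. We will build a single projection complex from all of $\calR_1$, which allows us to choose $L$ afterward.

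\begin{lemma}\label{lem:axes}
Each element of $\calR_L$ acts hyperbolically on $Y$ with translation length at least $L$. The axes of distinct elements of $\calR_1$ share at most $9$ edges. Each of these axes contains a turn.
\end{lemma}

\begin{proof}
Write $r = \gamma(r_n)$ as $u\,cW_1cW_2 \cdots cW_{n+10}\,c$, where $W_i = \gamma(W_{n,i})$ and $c$ is a stable letter. By Lemma~\ref{lem:tree}(1), the element $u$ moves $y_0$ by at most $1$. By Lemma~\ref{lem:tree}(3), the vertices
\[ uy_0,\ ucy_0,\ ucW_1cy_0,\ \dots,\ ry_0 \]
form a directed path with $n + 11$ edges whose turns are labeled $W_1,\dots,W_{n+10}$. Removing its first and last edges leaves a path that we call the \emph{core}.

Precede the directed path by $[y_0,uy_0]$ and concatenate all $\grp{r}$--translates of the result. We get a bi-infinite path in which at most one edge per period is crossed against its orientation. If that edge backtracks with an adjacent edge, delete this pair from every period; what remains is directed. In either case we obtain an $r$--invariant geodesic, made of the translates of the core separated by gaps of one to three edges. This is the axis of $r$, and the translation length is at least $n + 10$.

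Mark the interior vertices of the translates of the core, and transport the marks to the axes of conjugates of $r$. Along an axis, runs of $n + 8 \geq 9$ marked vertices alternate with runs of at most $4$ unmarked ones. So among any $9$ consecutive vertices, at most $4$ are unmarked.

Let $r' = \gamma'(r_{n'})$ and $e,e' \in E$, and suppose that the axes of $ere^{-1}$ and $e'r'e'^{-1}$ share $10$ edges. One of the $9$ interior vertices of the common segment is marked on both axes. Reading the label of the turn at this vertex gives $\gamma(W_{n,i}) = \gamma'(W_{n',i'})$ for some $i$ and $i'$. Thus $(n,i) = (n',i')$ and $r = r'$. Moreover, there are integers $j$ and $j'$ such that $er^j$ and $e'r^{j'}$ agree on the turn of the core labeled $W_i$. By Lemma~\ref{lem:tree}(2) we have $er^j = e'r^{j'}$, and so $ere^{-1} = e'r'e'^{-1}$.
\end{proof}

\begin{proposition}\label{prop:N}
For all sufficiently large $L$, the $\Gamma$--group $N = E/\grp{\calR_L}$ has the following properties.
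\begin{enumerate}
\item It is generated by the images of the $a_x$ and $c_x$.
\item The images of $a_x$, $t_\sigma$ and $\kappa$ have infinite order.
\item The group $N \rtimes Q$ is acylindrically hyperbolic.
\end{enumerate}
\end{proposition}

\begin{proof}
Each element of $\calS$ equals $e_n$ for some $n \geq L$, and the relation $r_n = 1$ expresses it in terms of the $a_x$ and $c_x$. This gives (1). Item (2) holds because $\chi$ vanishes on $\calR_L$.

For (3), let $H = E \rtimes Q$ and let $\Y$ be the set of axes of elements of $\calR_1$. By Lemma~\ref{lem:axes}, each $\ell \in \Y$ is the axis of a unique $r_\ell \in \calR_1$, and so $r_{h\ell} = hr_\ell h^{-1}$ for $h \in H$. The nearest point projection of one axis to another has diameter at most $9$. Let $d_\ell(\ell',\ell'')$ be the diameter of the union of the projections of $\ell'$ and $\ell''$ to $\ell$. These functions are symmetric and $H$--invariant, and they satisfy the triangle inequality.

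We check (P1) and (P2) with $\theta = 27$. Suppose that $d_\ell(\ell',\ell'') > 27$. Then the two projections are at distance at least $10$, and the segment of $\ell$ between them lies on the shortest path from $\ell'$ to $\ell''$. In particular, the projection of $\ell'$ to $\ell''$ is contained in that of $\ell$, so $d_{\ell''}(\ell',\ell) \leq 9$. This gives (P1). The shortest path from $\ell'$ to $\ell''$ has finitely many subsegments of length $10$, and each lies on at most one axis. This gives (P2). Let $\calP$ be the resulting projection complex.

An element of $H$ that preserves $\ell$ commutes with $r_\ell$, so it acts on $\ell$ as a translation. If it also preserves a second axis, then it preserves a bounded subset of $\ell$. It then fixes $\ell$ pointwise and is trivial by Lemma~\ref{lem:tree}(2). Thus distinct axes have trivial common stabilizer.

Take distinct axes $\ell$ and $\ell'$, and let $h = r_{\ell'}$. By the previous paragraph, $h\ell \neq \ell$. For $g = hr_\ell^j$ we have
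\[ d_\ell(g^{-1}\ell,g\ell) = d_\ell(r_\ell^{-j}h^{-1}\ell,h\ell), \]
which tends to infinity with $j$. So \eqref{eq:wpd} holds for large $j$. As $H$ contains $Q$, it is not virtually cyclic, and its action on $\calP$ is a non-elementary WPD action.

Finally, set $R_\ell = \grp{r_\ell}$ if $r_\ell \in \calR_L$, and $R_\ell = \{1\}$ otherwise. By Lemma~\ref{lem:axes}, this is an equivariant $L$--spinning family. The complex $\calP$ does not depend on $L$. Hence Theorem~\ref{thm:CM} shows that $H/\grp{\calR_L} = N \rtimes Q$ is acylindrically hyperbolic for large $L$.
\end{proof}

\section{Bounding area via bending}\label{sec:bending}

From now on we fix $N$ as in Proposition~\ref{prop:N} and set $G' = N \rtimes Q'$. In this section we attach an area to each chain and show that these areas are uniformly bounded.

Let $K \leq G'$ be generated by $Q'$ and the images of $J$ and $\kappa$. The image of $\kappa$ is central in $K$ and has infinite order. Let $X = G'/K$, with base point $o = K$. Elements of $E$ act on $X$, and in representations of $G'$, through their images in $N$. For $q \in Q'$ and $g \in E$ we have $q \cdot go = q(g)o$.

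Fix a mixing unitary representation $\pi$ of $G'$ and a bounded cocycle $\omega = \delta\alpha$ on $X$ with $\|\omega\|_\infty \leq 1$. As points of $X$ have infinite stabilizers, $\alpha(x,x) = \omega(x,x,x) = 0$ for all $x \in X$.

\ip{Area.} The \emph{area} of a chain $\xi = (g_0,\dots,g_n)$ in $\Phi$ is the vector
\[ \Area(\xi) = \sum_{i=1}^{n-1} \omega(g_0o,g_io,g_{i+1}o) = \sum_{i=1}^n \alpha(g_{i-1}o,g_io) - \alpha(g_0o,g_no). \]
The first expression shows that
\begin{equation}\label{eq:equivariance}
\Area(g\xi) = \pi(g)\Area(\xi) \quad \text{and} \quad \Area(q(\xi)) = \pi(q)\Area(\xi) \qquad \text{for } g \in \Phi,\ q \in Q'.
\end{equation}
Suppose that listing a chain $\xi$ and then a chain $\eta$ gives a chain $\xi\eta$, and that the last entry of $\xi$ and the first entry of $\eta$ define the same point of $X$. By the second expression, $\Area(\xi\eta) - \Area(\xi) - \Area(\eta)$ is a single value of $\omega$. Hence
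\begin{equation}\label{eq:concatenate}
\|\Area(\xi\eta) - \Area(\xi) - \Area(\eta)\| \leq 1.
\end{equation}

\begin{lemma}\label{lem:area}
The following statements hold.
\begin{enumerate}
\item A chain of weight at most $1$ has area $0$.
\item For any grid over $\xi$, one of its sides $\eta$ satisfies $\|\Area(\eta)\| \geq \frac12(\|\Area(\xi)\| - 1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f \in \Phi$ and $\sigma = (g,h) \in \Sigma$. By the definition of $J$, the element $ft_\sigma f^{-1}$ fixes $fo$, $fgo$ and $fho$, and it has infinite order in $G'$. Hence
\begin{equation}\label{eq:triangle}
\omega(f_0o,f_1o,f_2o) = 0 \quad \text{whenever all of the elements } f_i^{-1}f_j \text{ are short.}
\end{equation}
If $(g_0,\dots,g_n)$ has weight at most $1$, then every $g_i^{-1}g_j$ is short. This gives (1).

For (2), consider lattice paths from $(0,0)$ to $(n,n)$ in the region $i \leq j$, with steps $(1,0)$, $(0,1)$ and $(1,1)$. By Lemma~\ref{lem:grid}(1), each of them gives a chain in the grid. By the same lemma and \eqref{eq:triangle}, the area is unchanged when a step $(1,1)$ is traded for two consecutive steps with the same sum. Using such trades, we can replace each step of the diagonal by $(0,1)$ followed by $(1,0)$, and then move all of the steps $(0,1)$ to the front. Therefore $\Area(\xi) = \Area(\xi^-\xi^+)$, and (2) follows from \eqref{eq:concatenate}.
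\end{proof}

\begin{proposition}\label{prop:area}
Every chain $\xi$ satisfies $\|\Area(\xi)\| \leq 19$.
\end{proposition}

\begin{proof}
For an integer $w \geq 1$, let $M(w)$ be the supremum of $\|\Area(\xi)\|$ over chains of weight at most $w$. By \eqref{eq:equivariance} it suffices to consider chains starting at $1$. Such a chain lies in some $\Phi_k$, so it has a grid with any given tag.

We first observe that $M(w)$ is finite. Lemma~\ref{lem:area}(1) says that $M(1) = 0$. Using grids with tag $\circ$, Lemmas~\ref{lem:grid}(2) and~\ref{lem:area}(2) give $M(2w) \leq 2M(w) + 1$. As $M$ is non-decreasing, it is finite everywhere.

Now let $\xi$ be a chain of weight at most $w$ that starts at $1$, and suppose that $A = \|\Area(\xi)\|$ is at least $1$. Let $u_1,\dots,u_9$ be the neighbors of $v_0$.

\medskip \noindent \emph{Claim.} For each $i$ there is a grid with tag $(v_0,u_i)$ or $(u_i,v_0)$, over a chain of weight at most $w$, whose side at $v_0$ has area of norm at least $(A-1)/2$.

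\medskip \noindent Take a grid over $\xi$ with tag $(v_0,u_i)$. By Lemma~\ref{lem:area}(2), one of its sides has area of norm at least $(A-1)/2$. If it is the side at $v_0$, we are done. Otherwise, apply an element $q \in Q'$ that exchanges $v_0$ and $u_i$. It takes the side at $u_i$ to the side at $v_0$ of a grid over $q(\xi)$ with tag $(u_i,v_0)$. We have $\wt(q(\xi)) = \wt(\xi)$, and $q$ preserves norms of areas by \eqref{eq:equivariance}. This proves the claim.

\medskip

Let $\zeta_i$ be the side given by the claim, translated so as to start at $1$. Fix $\epsilon > 0$. We place these chains end to end, bending at each junction. Set $\eta_1 = \zeta_1$. If $\eta_i$ has been defined and has last entry $g$, set
\[ \eta_{i+1} = g\,a_1^{\,j}\,\zeta_{i+1} \]
for an integer $j$ to be chosen. As $a_1$ fixes $o$, the image of $\eta_{i+1}$ in $X$ starts at $go$ for every $j$. Since $a_1$ has infinite order in $G'$ and $\pi$ is mixing, the vector
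\[ \Area(\eta_{i+1}) = \pi(g)\pi(a_1)^j\Area(\zeta_{i+1}) \]
tends weakly to $0$ as $j \to \infty$, while its norm is constant. We choose $j$ so that its inner product with $\Area(\eta_1) + \dots + \Area(\eta_i)$ has absolute value at most $\epsilon$. After eight steps we have
\[ \Bigl\| \sum_{i=1}^9 \Area(\eta_i) \Bigr\|^2 \geq 9\Bigl(\frac{A-1}{2}\Bigr)^2 - 16\epsilon. \]

By Lemma~\ref{lem:merge}, the chain $\eta_1 \cdots \eta_9$ has weight at most $w$. By \eqref{eq:concatenate}, its area is within $8$ of $\sum_i \Area(\eta_i)$. Letting $\epsilon \to 0$, we find that
\[ M(w) \geq \tfrac32(A - 1) - 8. \]
This inequality is trivially true when $A < 1$ as well. Taking the supremum over $\xi$ gives $M(w) \geq \frac32 M(w) - \frac{19}{2}$. Since $M(w)$ is finite, we conclude that $M(w) \leq 19$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof main}

We can now assemble the pieces. The remaining point is that the area of a chain depends only on the images of its endpoints in $N$, and so provides a bounded primitive for the cocycle.

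\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G = N \rtimes Q$ and $G' = N \rtimes Q'$. By Proposition~\ref{prop:N}(1) and Lemma~\ref{lem:bilipschitz}, these groups are finitely generated and bi-Lipschitz equivalent. By Proposition~\ref{prop:N}(3), the group $G$ is acylindrically hyperbolic. For any such group, the kernel of the comparison map $H^2_b(G,\ell^2(G)) \to H^2(G,\ell^2(G))$ is infinite dimensional~\cite{HO}; see~\cite[Section~2.4]{Osin}. This proves (1) and (2).

Let $\pi$ be a mixing unitary representation of $G'$ and take a class in $H^2_b(G',\pi)$. By Lemma~\ref{lem:descend}, it is represented by a bounded cocycle $\omega = \delta\alpha$ on $X = G'/K$. After scaling, we may assume that $\|\omega\|_\infty \leq 1$. For a chain $\xi = (g_0,\dots,g_n)$, write
\[ \alpha(\xi) = \sum_{i=1}^n \alpha(g_{i-1}o,g_io), \qquad \text{so that} \qquad \Area(\xi) = \alpha(\xi) - \alpha(g_0o,g_no). \]

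Suppose first that $g_0$ and $g_n$ have the same image in $N$, and let $h = g_ng_0^{-1}$. The chains $\xi,h\xi,\dots,h^{k-1}\xi$ fit together end to end, and they all trace the same loop in $X$. Their concatenation has area $k\,\alpha(\xi)$. By Proposition~\ref{prop:area} this is bounded independently of $k$, so $\alpha(\xi) = 0$.

The map $\Phi \to N$ is onto and $\Phi$ is generated by short elements. So for any $m,m' \in N$ there is a chain $\xi$ whose first and last entries map to $m$ and $m'$. The vector $\alpha(\xi)$ depends only on $m$ and $m'$. Indeed, fix a chain $\eta$ whose endpoints map to $m'$ and $m$. A translate of $\eta$ by an element of $\ker(\Phi \to N)$ can be appended to $\xi$, and the previous paragraph then gives $\alpha(\xi) = -\alpha(\eta)$. We may therefore define
\[ \beta(m,m') = -\Area(\xi) = \alpha(mo,m'o) - \alpha(\xi). \]

Let $G'$ act on the set $N$ by $(nq) \cdot m = n\,q(m)$. The map $\beta$ is $G'$--equivariant by \eqref{eq:equivariance} and bounded by Proposition~\ref{prop:area}. Since $\alpha(\xi)$ is additive under concatenation,
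\[ \delta\beta(m,m',m'') = \delta\alpha(mo,m'o,m''o) = \omega(mo,m'o,m''o). \]
The quotient map $G' \to X$ is the composition of the equivariant maps $nq \mapsto n$ and $n \mapsto no$. Pulling $\beta$ back along the first of them shows that the class of $\omega$ is zero. This proves (3).
\end{proof}

Corollary~\ref{co:classes} follows, as $G$ lies in $\Creg \subseteq \C$ and $G'$ does not lie in $\C$.

\section{Proof of Theorem~\ref{thm:quasicocycles}}\label{sec:proof quasicocycles}

Theorem~\ref{thm:main} reduces the statement about quasi-cocycles on $G'$ to a fixed point property for affine actions. The elements $\kappa$ and $t_\sigma$ supply the fixed point.

\begin{proof}[Proof of Theorem~\ref{thm:quasicocycles}]
We keep the groups $G$ and $G'$ of Section~\ref{sec:proof main}. A nonzero class in the kernel of the comparison map for $G$ is represented by the coboundary of an unbounded quasi-cocycle $G \to \ell^2(G)$.

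Let $b \from G' \to \ell^2(G')$ be a quasi-cocycle. Since $H^2_b(G',\ell^2(G')) = 0$, it is at bounded distance from a cocycle, so we may assume that $b$ is a cocycle. It suffices to show that the affine isometric action $v \mapsto gv + b(g)$ has a fixed point. Note that an element of infinite order has at most one fixed point, because its linear part fixes no nonzero vector.

As $Q'$ is not amenable, there is a constant $C$ such that $\|v\| \leq C\max_s \|v - sv\|$ for all $v \in \ell^2(G')$, where $s$ ranges over a basis of $Q'$. Each such $s$ commutes with $\kappa$, so
\[ b(\kappa^j) - s\,b(\kappa^j) = b(s) - \kappa^j b(s) \qquad \text{for all } j \in \Z. \]
Hence $b$ is bounded on $\grp{\kappa}$, and $\kappa$ has a unique fixed point $v$. As $\kappa$ is central in $K$, all of $K$ fixes $v$.

Let $g \in \Phi$ be short and let $t = t_{(g,g)}$. The images of $t$ and $g^{-1}tg$ lie in $K$, so $t$ fixes both $v$ and its translate by $g$. Since $t$ has infinite order in $G'$, the element $g$ fixes $v$. The images of the short elements together with $Q' \leq K$ generate $G'$. Thus $G'$ fixes $v$, and $b$ is bounded.
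\end{proof}

\begin{thebibliography}{99}

\bibitem{BN} J.~Behrstock and W.~Neumann, Quasi-isometric classification of graph manifold groups, \emph{Duke Math. J.} 141 (2008), 217--240.

\bibitem{BV} M.~Bekka and A.~Valette, Group cohomology, harmonic functions and the first $L^2$-Betti number, \emph{Potential Anal.} 6 (1997), 313--326.

\bibitem{BBF} M.~Bestvina, K.~Bromberg and K.~Fujiwara, Constructing group actions on quasi-trees and applications to mapping class groups, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 122 (2015), 1--64.

\bibitem{BF} M.~Bestvina and K.~Fujiwara, Bounded cohomology of subgroups of mapping class groups, \emph{Geom. Topol.} 6 (2002), 69--89.

\bibitem{BW} J.~Block and S.~Weinberger, Aperiodic tilings, positive scalar curvature and amenability of spaces, \emph{J. Amer. Math. Soc.} 5 (1992), 907--918.

\bibitem{BM} M.~Burger and N.~Monod, Bounded cohomology of lattices in higher rank Lie groups, \emph{J. Eur. Math. Soc.} 1 (1999), 199--235.

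\bibitem{CM} M.~Clay and J.~Mangahas, Hyperbolic quotients of projection complexes, \emph{Groups Geom. Dyn.} 16 (2022), 225--246; arXiv:2005.14232.

\bibitem{CMM} M.~Clay, J.~Mangahas and D.~Margalit, Right-angled Artin groups as normal subgroups of mapping class groups, \emph{Compos. Math.} 157 (2021), 1807--1852.

\bibitem{DHS} F.~Dahmani, M.~Hagen and A.~Sisto, Dehn filling Dehn twists, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 151 (2021), 28--51.

\bibitem{Drutu} C.~Dru\c{t}u, Relatively hyperbolic groups: geometry and quasi-isometric invariance, \emph{Comment. Math. Helv.} 84 (2009), 503--546.

\bibitem{Dyubina} A.~Dyubina, Instability of the virtual solvability and the property of being virtually torsion-free for quasi-isometric groups, \emph{Int. Math. Res. Not.} (2000), no.~21, 1097--1101.

\bibitem{Frigerio} R.~Frigerio, \emph{Bounded cohomology of discrete groups}, Math. Surveys Monogr. 227, Amer. Math. Soc., 2017.

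\bibitem{GHPS} A.~Goldsborough, M.~Hagen, H.~Petyt and A.~Sisto, with an appendix by J.~Russell, Induced quasi-isometries of hyperbolic spaces, Markov chains, and acylindrical hyperbolicity, arXiv:2309.07013.

\bibitem{Ham} U.~Hamenst\"adt, Bounded cohomology and isometry groups of hyperbolic spaces, \emph{J. Eur. Math. Soc.} 10 (2008), 315--349.

\bibitem{HMP} S.~Hughes and E.~Mart\'inez-Pedroza, Hyperbolically embedded subgroups and quasi-isometries of pairs, arXiv:2202.00536.

\bibitem{HO} M.~Hull and D.~Osin, Induced quasicocycles on groups with hyperbolically embedded subgroups, \emph{Algebr. Geom. Topol.} 13 (2013), 2635--2665.

\bibitem{LS} R.~Lyndon and P.~Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{MMS} I.~Mineyev, N.~Monod and Y.~Shalom, Ideal bicombings for hyperbolic groups and applications, \emph{Topology} 43 (2004), 1319--1344.

\bibitem{Monod} N.~Monod, An invitation to bounded cohomology, \emph{Proceedings of the International Congress of Mathematicians (Madrid, 2006)}, Vol.~II, 1183--1211.

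\bibitem{MS} N.~Monod and Y.~Shalom, Orbit equivalence rigidity and bounded cohomology, \emph{Ann. of Math. (2)} 164 (2006), 825--878.

\bibitem{Osin} D.~Osin, Groups acting acylindrically on hyperbolic spaces, \emph{Proceedings of the International Congress of Mathematicians (Rio de Janeiro, 2018)}; arXiv:1712.00814.

\bibitem{PW} P.~Papasoglu and K.~Whyte, Quasi-isometries between groups with infinitely many ends, \emph{Comment. Math. Helv.} 77 (2002), 133--144.

\bibitem{Thom} A.~Thom, Low degree bounded cohomology and $L^2$-invariants for negatively curved groups, \emph{Groups Geom. Dyn.} 3 (2009), 343--358.

\end{thebibliography}

\end{document}
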